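\documentclass[12pt]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Rd}{\mathbf{R}^d}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\TL}{\mathbf{T}_L}
\newcommand{\ex}{\mathbf{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\kb}[2]{|#1\rangle\langle #2|}

\begin{document}
\title[Condensation for fractional Schr\"odinger operators]{Bose--Einstein condensation for many-body Schr\"odinger operators based on fractional Laplacians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ bosons with kinetic energy $(-\Delta)^{\alpha/2}$, $\alpha\in(0,2)$, and a bounded repulsive pair interaction, and prove Bose--Einstein condensation in the thermodynamic limit. At weak coupling the ground state is almost completely condensed for every $\alpha$ and in every dimension $d$, including $d=1$. For $\alpha<d$ the ground state also condenses at any fixed coupling and low density, and the weakly interacting gas condenses at every temperature below the critical temperature of the ideal gas. For $\alpha\ge d$ it condenses at no positive temperature. The proofs use an estimate, uniform in the volume, which carries phase coherence from one length scale to all larger ones by means of long jumps.
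\end{abstract}

\maketitle

\section{Introduction and statement of results}

This paper concerns the ground state and the Gibbs state of many interacting particles whose kinetic energy is the fractional Laplacian. We show that these states exhibit Bose--Einstein condensation when the number of particles and the volume tend to infinity while the density and the interaction stay fixed.

Let $d\ge1$, $\alpha\in(0,2)$, and let $\Omega$ be the torus $\TL=\Rd/L\Z^d$ or the space $\Rd$. On the symmetric functions in $L^2(\Omega^N)$ we consider
\[
H=\sum_{i=1}^N\big((-\Delta_i)^{\alpha/2}+q(x_i)\big)+gV,\qquad V=\sum_{i<j}v(x_i-x_j),\qquad g\ge0 .
\]
Thus $e^{-tH}$ is a Feynman--Kac semigroup of $N$ independent symmetric $\alpha$-stable processes. On the torus we take $q=0$. On $\Rd$ we assume that $q\ge0$ is locally bounded and $q(x)\to\infty$ as $|x|\to\infty$. Throughout, $v\ge0$ is bounded, measurable and even, and
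\[
v(x)=0\ \text{ for }|x|>R,\qquad v(x)\ge v_0\ \text{ for }|x|\le R_0,
\]
for some $R,R_0,v_0>0$. On the torus $v$ is periodized and $L>2R$.

For one particle the ground state $\varphi_1$ is well understood. After the work of R.~Carmona, W.~C.~Masters and B.~Simon \cite{CMS}, K.~Kaleta and T.~Kulczycki \cite{KK} proved that $\varphi_1(x)$ is comparable to $(1+q(x))^{-1}(1+|x|)^{-d-\alpha}$ for potentials comparable on unit balls, and characterized intrinsic ultracontractivity. For later developments see \cite{KL,KS}. Much of the motivation for these operators comes from many-body theory \cite{LY}, where one needs ground state estimates that are uniform in $N$. The lower bound in \cite{KK} is produced by one long jump. A jump across the whole system has weight $L^{-d-\alpha}$, and the spectral gap of the kinetic energy is of order $L^{-\alpha}$. Both vanish in the thermodynamic limit. We shall instead use jumps of all dyadic lengths.

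For $\alpha=2$ condensation of an interacting gas is a classical problem \cite{LSSY}. It was proved in boxes whose size is tied to the diluteness, see e.g.\ \cite{LS,Fo,Ju}, and for special lattice models by reflection positivity \cite{DLS,KLS}. The latter method also covers some long-range couplings \cite{FILS,BU}. The results closest to ours are in two recent preprints \cite{O1,O2}, which prove condensation of the dilute hard-sphere gas for $\alpha=2$, $d=3$, in the ground state and at some positive temperature. We do not use them. For $\alpha<2$ we know of no earlier proof of condensation for an interacting continuum gas in the thermodynamic limit.

The case $\alpha<2$ differs qualitatively from the classical one. For $\alpha=2$ there is no condensation at positive temperature in dimensions one and two \cite{Ho}. In dimension one it is absent even in the ground state: see \cite{Le} for impenetrable bosons and \cite{PS} for a general argument for compressible gases. For spin chains with couplings $|x|^{-1-\alpha}$, an ordered phase for $\alpha<2$ was predicted in \cite{MGG}.

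Our method combines the diamagnetic inequality for bosons \cite{Si} with an approximate measurement of the relative phase of two neighbouring boxes. It also uses coherent states, as is common in this subject \cite{LSSY}. The idea of summing losses over dyadic scales goes back to F.~J.~Dyson \cite{Dy}, see also \cite{KP}. No reflection positivity or correlation inequality is needed.

To state the results, let $T\ge0$ be the temperature. For $T=0$ let $\Gamma$ be the projection on the ground state of $H$. For $T>0$, which we consider only on the torus, let $\Gamma=e^{-H/T}/\tr e^{-H/T}$. Write $\av{X}=\tr X\Gamma$. For $f\in L^2(\Omega)$ put $\cN(f)=\sum_i(\kb ff)_i$. The one-particle density matrix $\gamma$ is defined by $(f,\gamma f)=\av{\cN(f)}$, and $\tr\gamma=N$. For a cube $\Lambda$ let
\[
\rho=N/|\Lambda|,\qquad n_0=|\Lambda|^{-1}(1_\Lambda,\gamma1_\Lambda).
\]
On the torus we always take $\Lambda=\TL$, so that $n_0$ is the mean number of particles of zero momentum. Limits in $N$ are taken at fixed $\rho$, $g$, $T$. Following \cite{PO}, \emph{condensation} means that $\liminf n_0/N>0$.

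Our main result holds for all $d\ge1$ and all $\alpha\in(0,2)$.

\begin{theorem}\label{th:weak}
Let $\Omega=\TL$ and $T=0$. For every $\rho>0$ and $\epsilon>0$ there are $g_0>0$ and $L_0$ such that
\[
n_0\ge(1-\epsilon)N\qquad\text{whenever }0<g\le g_0,\ L\ge L_0,\ N=\rho L^d .
\]
\end{theorem}

Expanding $\gamma$ in plane waves, we get at once a two-sided pointwise estimate with no decay in $|x-y|$.

\begin{corollary}
Under the conditions of Theorem \ref{th:weak} we have $(1-2\epsilon)\rho\le\gamma(x,y)\le\rho$ for all $x,y\in\TL$.
\end{corollary}

The coupling need not be small if the density is low or high. Part (i) below includes the dilute massless relativistic gas, $\alpha=1$, $d=3$. Part (ii) includes $d=1$.

\begin{theorem}\label{th:dens}
Let $\Omega=\TL$, $T=0$, and fix any $g>0$. There is $c>0$, independent of $\rho$, such that $\liminf n_0/N\ge c$ in each of the following cases:
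\begin{itemize}
\item[(i)] $\alpha<d$ and $\rho$ is small enough;
\item[(ii)] $v$ is continuous, $\widehat v\ge0$, and $\rho$ is large enough.
\end{itemize}
\end{theorem}

At positive temperature the threshold is $\alpha=d$. For $\alpha<d$ the critical density of the ideal gas is
\[
\rho_c(T)=(2\pi)^{-d}\int_{\Rd}\big(e^{|k|^\alpha/T}-1\big)^{-1}dk .
\]

\begin{theorem}\label{th:temp}
Let $\Omega=\TL$ and $T>0$.
\begin{itemize}
\item[(i)] If $\alpha<d$ and $\rho>\rho_c(T)$, then there are $c,g_0>0$ such that $\liminf n_0/N\ge c$ for all $0<g\le g_0$.
\item[(ii)] If $\alpha\ge d$, then $n_0/N\to0$ for all $\rho>0$ and $g\ge0$.
\end{itemize}
\end{theorem}

Part (ii) is an adaptation of Hohenberg's argument \cite{Ho}, included to show that the range of $\alpha$ in (i) is optimal.

Translation invariance is not essential. The next theorem treats confining potentials as in \cite{KK}. No regularity is assumed, so $q$ may contain an arbitrary periodic or random part of size $O(g)$.

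\begin{theorem}\label{th:trap}
Let $\Omega=\Rd$ and $T=0$. Let $0\le q_1\le q_2$ be locally bounded, with $q_1(x)\to\infty$ as $|x|\to\infty$. There are $c,g_0>0$ with the following property. If $0<g\le g_0$, $L=N^{1/d}\ge L_0(g)$ and
\[
g\,q_1(x/L)\le q(x)\le g\,q_2(x/L),\qquad x\in\Rd,
\]
then the largest eigenvalue of $\gamma$ is at least $cN$.
\end{theorem}

All the condensation statements follow from one estimate, which contains no smallness assumption. Let $\Lambda$ have side $2^pr$, where $p\ge0$ is an integer. Divide $\Lambda$ into cubes $Q$ of side $r$, called \emph{cells}, and continue this grid to $\Omega$. Fix $\chi\in C_c^\infty((0,1)^d)$ with
\[
0\le\chi\le1,\qquad \eta:=\|1-\chi\|_{L^2((0,1)^d)}\le1/8 .
\]
Let $\chi_Q$ be $\chi$ translated and dilated to $Q$, and let $N_A=\sum_i1_A(x_i)$. Put
\begin{gather*}
m(f)=\av{\cN(f)^{1/2}},\qquad M=\frac1{|\Lambda|r^d}\sum_{Q\subset\Omega}\av{N_Q^2},\qquad \lambda=r^{-\alpha}+\sup_\Lambda q,\\
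\kappa=\lambda\rho+g\Big(1+\frac Rr\Big)^{2d}\Big(\frac{\av V}{|\Lambda|}+\|v\|_1M\Big).
\end{gather*}
The quantity $r^{-d}m(\chi_Q)$ is the mean modulus of the order parameter at scale $r$.

\begin{theorem}\label{th:key}
Let $T=0$, or let $T>0$ and $\alpha<d$. There is a constant $C_\chi$, depending only on $d$, $\alpha$ and $\chi$, such that
\begin{equation}\label{eq:key}
\Big(\frac{n_0}{|\Lambda|}\Big)^{1/2}\ge\frac1{|\Lambda|}\sum_{Q\subset\Lambda}m(\chi_Q)-C_\chi\cR(r),
\end{equation}
where
\[
\cR(r)=(\kappa r^{\alpha-2d})^{1/6}+(Tr^{\alpha-d})^{1/2}+(\rho r^{-d})^{1/4}+r^{-d/2}.
\]
\end{theorem}

The exponents have a simple origin. A mismatch of phases between neighbouring boxes of size $\ell$ wastes a jump energy of order $\ell^{d-\alpha}$. Detecting it costs an energy of order $\ell^{-d}$ and one bit of entropy. At zero temperature the mismatch is therefore bounded by a power of $\ell^{\alpha-2d}$, and this is summable over dyadic $\ell$ even for $d=1$.

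In particular, at any coupling and density, a ground state without condensate must lose its local order at a definite rate.

\begin{corollary}\label{cor:rate}
Let $\Omega=\TL$, $T=0$, $g>0$, $\rho>0$ and $\delta=\min\{(2d-\alpha)/6,\,d/4\}$. There is $C$, independent of $L$, such that for all $r=2^{-p}L\ge1$
\[
r^{-d}m(\chi_Q)\le(n_0/L^d)^{1/2}+Cr^{-\delta}.
\]
\end{corollary}

Our results do not cover hard cores, and in Theorems \ref{th:dens}--\ref{th:trap} we do not determine the exact condensate fraction.

Section 2 collects basic facts and a lemma on two modes. Section 3 contains the uniform estimates of the relative phase and the proof of Theorem \ref{th:key}. Ground states are treated in Section 4 and positive temperatures in Section 5.

\section{Preliminaries}

The letters $C,c$ denote positive constants that may depend on $d$ and $\alpha$ and may change from line to line. In Sections 2 and 3 any other dependence is shown by a subscript. Inner products are antilinear in the first argument. We put $H_0=\sum_i(-\Delta_i)^{\alpha/2}$.

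Let $\nu(x)=\mathcal A|x|^{-d-\alpha}$ be the L\'evy density of the stable process. Put $j(x,y)=\nu(x-y)$ on $\Rd$, and let $j$ be its periodization on $\TL$. The operator $h=(-\Delta)^{\alpha/2}+q$ has the form
\begin{equation}\label{eq:form}
(f,hf)=\frac12\iint|f(x)-f(y)|^2j(x,y)\,dx\,dy+\int q|f|^2 .
\end{equation}
For a cube $B$ of side $s$ let $f_B$ be the mean of $f$ over $B$, and let
\[
\cE_B(f)=\frac12\iint_{B\times B}|f(x)-f(y)|^2\nu(x-y)\,dx\,dy .
\]
The sum of $\cE_B(f)$ over disjoint cubes is at most $(f,(-\Delta)^{\alpha/2}f)$. Since $\nu(x-y)\ge cs^{-d-\alpha}$ on $B\times B$,
\begin{equation}\label{eq:gap}
\int_B|f-f_B|^2\le Cs^\alpha\cE_B(f).
\end{equation}

The operator $h$ has compact resolvent (on $\Rd$ see \cite[Lemma 1]{KK}) and $V$ is bounded, so $H$ has discrete spectrum. By the Feynman--Kac formula $e^{-tH}$ has a positive kernel. Hence the ground state is unique and positive, and $\gamma(x,y)\ge0$ for every $T\ge0$. For a union $A$ of cells put $\chi_A=\sum_{Q\subset A}\chi_Q$. As $0\le\chi_\Lambda\le1_\Lambda$, we have
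\begin{equation}\label{eq:n0}
m(\chi_\Lambda)^2\le(\chi_\Lambda,\gamma\chi_\Lambda)\le|\Lambda|n_0 .
\end{equation}
Let $\varrho(x)=\gamma(x,x)$ be the particle density. From $\gamma(x,y)^2\le\varrho(x)\varrho(y)$ and the Schwarz inequality we get
\begin{equation}\label{eq:L1}
(f,\gamma f)\le\|f\|_1\int|f|\varrho .
\end{equation}
On the torus $\Gamma$ is translation invariant. Thus $\gamma$ is diagonal in the plane waves, with eigenvalues $n_k$, $k\in(2\pi/L)\Z^d$.

For a density matrix $\Sigma$ of finite energy let $S(\Sigma)=-\tr\Sigma\log\Sigma$ and $\cF(\Sigma)=\tr H\Sigma-TS(\Sigma)$. The entropy term is omitted when $T=0$. The state $\Gamma$ minimizes $\cF$, and the minimum equals $-T\log\tr e^{-H/T}$ if $T>0$. The same variational principle holds for bounded perturbations of $H$. The entropy is concave and unitarily invariant, and for $p_++p_-=1$, $p_\pm\ge0$,
\begin{equation}\label{eq:ent}
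S(p_+\Sigma_++p_-\Sigma_-)\le p_+S(\Sigma_+)+p_-S(\Sigma_-)+\log2 .
\end{equation}
These facts may be found in \cite{We}.

We need three elementary local estimates. First, divide each cell into at most $C_v(1+r)^d$ cubes $B$ of diameter at most $R_0$. Then $V\ge\frac{v_0}2\sum_BN_B(N_B-1)$, so the Schwarz inequality gives
\begin{equation}\label{eq:M}
M\le C_v(1+r^{-1})^d\big(\rho+\av V/|\Lambda|\big).
\end{equation}
Second, let $N_Q^+=N_Q-r^{-d}\cN(1_Q)$ be the number of particles in $Q$ that are not in the constant mode of $Q$. By \eqref{eq:gap} and the definition of $\eta$,
\begin{equation}\label{eq:loc}
\sum_QN_Q^+\le Cr^\alpha H_0,\qquad(1-2\eta)N_Q-N_Q^+\le r^{-d}\cN(\chi_Q)\le N_Q .
\end{equation}
Both $N_Q^+$ and $\cN(\chi_Q)$ commute with $N_Q$. Third, H\"older's inequality gives $\av Y\le\av{Y^{1/2}}^{2/3}\av{Y^2}^{1/3}$ for $Y\ge0$. Applying it to $Y=r^{-d}\cN(\chi_Q)$, jointly with the sum over cells, we obtain
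\begin{equation}\label{eq:holder}
\frac1{|\Lambda|}\sum_{Q\subset\Lambda}m(\chi_Q)\ge\frac{\sigma^{3/2}}{M^{1/2}},\qquad\text{where}\quad\sigma=\frac1{|\Lambda|r^d}\sum_{Q\subset\Lambda}(\chi_Q,\gamma\chi_Q).
\end{equation}
By \eqref{eq:loc},
\begin{equation}\label{eq:sigma}
\sigma|\Lambda|\ge\tfrac34\av{N_\Lambda}-Cr^\alpha\av{H_0}.
\end{equation}

For orthonormal $\phi_1,\phi_2\in L^2(\Omega)$ and $\vartheta\in\R$ define
\begin{equation}\label{eq:O}
o_\vartheta=(e^{i\vartheta}-1)\kb{\phi_1}{\phi_2}+(e^{-i\vartheta}-1)\kb{\phi_2}{\phi_1},\qquad O_\vartheta=\sum_{i=1}^N(o_\vartheta)_i .
\end{equation}
Note that $\|o_\vartheta\|\le2$. The next lemma says that $m$ is almost additive on $\phi_1,\phi_2$ when the positive parts of all the $O_\vartheta$ are small.

\begin{lemma}\label{lm:two}
Suppose that $\av{(O_\vartheta)_+}\le\delta$ for all $\vartheta$, and let $\bar n=\av{\cN(\phi_1)+\cN(\phi_2)}$. Then
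\[
m(\phi_1)+m(\phi_2)-m(\phi_1+\phi_2)\le C\big(\delta^{1/2}+(\bar n+1)^{1/4}\big).
\]
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the span of $\phi_1,\phi_2$. The bosonic Fock space over $L^2(\Omega)$ is the tensor product of the Fock spaces over $\mathcal K$ and $\mathcal K^\perp$. Let $\Sigma$ be the reduction of $\Gamma$ to the first factor. Let $Z$ be a random vector in $\mathcal K$ with the Husimi density $\pi^{-2}(\xi_z,\Sigma\xi_z)$, where $\xi_z$ is the normalized coherent vector of $z\in\mathcal K$. In the occupation basis of \emph{any} orthonormal basis $f_1,f_2$ of $\mathcal K$,
\[
\xi_z=e^{-\|z\|^2/2}\sum_{k_1,k_2\ge0}\frac{z_1^{k_1}z_2^{k_2}}{\sqrt{k_1!\,k_2!}}\,|k_1,k_2\rangle,\qquad z_a=(f_a,z).
\]
Integrating over the arguments of $z_1,z_2$, we see that $(|(f_1,Z)|^2,|(f_2,Z)|^2)$ has the law of the following pair $(Y_1,Y_2)$. First draw $(k_1,k_2)$ from the joint distribution of $\cN(f_1),\cN(f_2)$ in the state $\Gamma$. Then draw independent gamma variables $Y_a$ with shape $k_a+1$ and scale $1$.

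A gamma variable $Y$ with shape $k+1$ has mean and variance $k+1$, and $\ex Y^{-1}=1/k$ for $k\ge1$. Hence $\ex|Y-k|\le1+\sqrt{k+1}$, and Jensen's inequality gives $\sqrt k\le\ex\sqrt Y\le\sqrt k+1$. The latter bound yields
\begin{equation}\label{eq:hus}
m(f)\le\ex|(f,Z)|\le m(f)+\|f\|_2,\qquad f\in\mathcal K .
\end{equation}
The former, used in an eigenbasis of $o_\vartheta$, yields
\[
\ex(Z,o_\vartheta Z)_+\le\delta+C\sqrt{\bar n+1}.
\]

Put $\zeta_a=(\phi_a,Z)$ and write $\bar\zeta_1\zeta_2=te^{i\theta}$ with $t\ge0$, $|\theta|\le\pi$. Then $(Z,o_\vartheta Z)=2t(\cos(\theta+\vartheta)-\cos\theta)$, and
\[
\int_{-\pi}^\pi\big(\cos(\theta+\vartheta)-\cos\theta\big)_+d\vartheta=2\big(\sin|\theta|-|\theta|\cos\theta\big)\ge c|\theta|^3 .
\]
Therefore $\ex[t|\theta|^3]\le C(\delta+\sqrt{\bar n+1})$. Finally, for $t>0$,
\[
|\zeta_1|+|\zeta_2|-|\zeta_1+\zeta_2|=\frac{2t(1-\cos\theta)}{|\zeta_1|+|\zeta_2|+|\zeta_1+\zeta_2|}\le\frac{\sqrt t\,\theta^2}2\le(t|\theta|^3)^{1/2},
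\]
and the left side vanishes for $t=0$. Take expectations and apply the Schwarz inequality and \eqref{eq:hus}.
\end{proof}

\section{Uniform estimates of the relative phase}

In this section the constants do not depend on $N$, $\Lambda$, $r$, $T$, $g$, $q$ or $v$.

Let $\cP_{pd}=\{\Lambda\}$. Obtain $\cP_{i-1}$ from $\cP_i$ by halving a longest side of every box, in the same direction for all boxes. Then $\cP_0$ consists of the cells in $\Lambda$. Fix $1\le i\le pd$ and put $\ell=2^{i/d}r$. Each $A\in\cP_i$ has volume $\ell^d$ and diameter at most $2\sqrt d\,\ell$, and is the union of two boxes $A_1,A_2\in\cP_{i-1}$. We define $O_\vartheta$ by \eqref{eq:O} with
\[
\phi_a=\chi_{A_a}/\|\chi_{A_a}\|_2,\qquad a=1,2 .
\]
The two norms are equal and their squares lie in $[\ell^d/4,\ell^d]$. So $0\le\phi_a\le2\ell^{-d/2}$. With $b=\frac14\mathcal A(2\sqrt d)^{-d-\alpha}\ell^{-\alpha}$ we therefore have
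\begin{equation}\label{eq:jump}
w(x,y):=b\big(\phi_1(x)\phi_2(y)+\phi_2(x)\phi_1(y)\big)\le j(x,y).
\end{equation}
This is where the long jumps enter.

The first lemma is a form of the diamagnetic inequality. It says that attaching a phase to a part of the jumps between $A_1$ and $A_2$ cannot lower the free energy.

\begin{lemma}\label{lm:dia}
For every $\vartheta$ and every density matrix $\Sigma$ of finite energy,
\[
\cF(\Sigma)-b\tr O_\vartheta\Sigma\ge\cF(\Gamma).
\]
\end{lemma}

\begin{proof}
Let $B_\vartheta=\sum_i(e^{i\vartheta}\kb{\phi_1}{\phi_2}+e^{-i\vartheta}\kb{\phi_2}{\phi_1})_i$ and $H'=H+bB_0$, acting on all of $L^2(\Omega^N)$. Then $H-bO_\vartheta=H'-bB_\vartheta$. Adding the integral operator with kernel $w$ to $h$ replaces $j$ in \eqref{eq:form} by $j-w$, and $q$ by $q+\int w(\cdot,y)dy$. By \eqref{eq:jump} and the Beurling--Deny criterion, $e^{-tH'}$ preserves positivity. Also $|B_\vartheta\psi|\le B_0|\psi|$ pointwise. Comparing the perturbation series around $H'$ term by term, we get
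\[
|e^{-t(H-bO_\vartheta)}\mathcal S\psi|\le e^{-tH}\mathcal S|\psi|,
\]
where $\mathcal S$ is the projection on symmetric functions.

Pointwise domination implies the corresponding inequalities for the operator norm and the Hilbert--Schmidt norm. The first gives $H-bO_\vartheta\ge\inf\operatorname{spec}H$ on symmetric functions, which is the assertion for $T=0$. The second, with $t=1/(2T)$, gives $\tr e^{-(H-bO_\vartheta)/T}\le\tr e^{-H/T}$. The variational principle then gives the assertion for $T>0$.
\end{proof}

Next we bound the energy cost of the unitary group generated by $O_\vartheta$.

\begin{lemma}\label{lm:cost}
There are numbers $K_A>0$, $A\in\cP_i$, with $\sum_AK_A\le C_\chi\kappa|\Lambda|$, such that for all $\vartheta,s\in\R$ the operators $U_s=e^{isO_\vartheta}$ satisfy
\[
\tfrac12\av{U_s^*HU_s+U_{-s}^*HU_{-s}}-\av H\le K_As^2 .
\]
\end{lemma}

\begin{proof}
We have $U_s=u_s^{\otimes N}$, where $u_s=e^{iso_\vartheta}$. Let $P$ be the projection on the span of $\phi_1,\phi_2$. Then $u_s=1+d_s$, where
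\[
d_s=Pd_sP,\qquad\|d_s\|\le2|s|,\qquad\|d_s+d_{-s}\|\le4s^2 .
\]
Since $\phi_1,\phi_2$ belong to the domain of $h$, the operator $U_s^*HU_s-H$ is bounded.

We begin with the one-body part. Put $G_A=\lambda1_A+\sum_{Q\subset A}|(-\Delta)^{\alpha/2}\chi_Q|$. On $\Rd$ we have $|(-\Delta)^{\alpha/2}\chi(x)|\le C_\chi(1+|x|)^{-d-\alpha}$. By scaling, and by periodization on the torus, it follows that
\[
\|G_A\|_1\le C_\chi\lambda\ell^d,\qquad\sum_{A\in\cP_i}G_A\le C_\chi\lambda,\qquad|h\phi_a|\le2\ell^{-d/2}G_A .
\]
Let $I_A=\int G_A\varrho$. Then $\sum_AI_A\le C_\chi\lambda N$. Using \eqref{eq:L1} for the first inequality, we get
\[
(h\phi_a,\gamma h\phi_a)\le C_\chi\lambda I_A,\qquad(\phi_a,\gamma\phi_a)\le\av{N_A}\le I_A/\lambda,\qquad|(\phi_a,h\phi_{a'})|\le C_\chi\lambda .
\]
Now $u_s^*hu_s-h=d_s^*h+hd_s+d_s^*hd_s$. After averaging over $\pm s$, the trace of this operator against $\gamma$ is a sum of a fixed number of terms with coefficients $O(s^2)$. Up to complex conjugation they have the form $(\phi_a,\gamma h\phi_{a'})$ or $(\phi_a,h\phi_{a'})(\phi_{a''},\gamma\phi_{a'''})$. So the one-body part is at most $C_\chi I_As^2$.

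For the interaction, define $\gamma_2$ by $\av{\sum_{i<j}X_{ij}}=\tr\gamma_2X$, and regard $v=v(x_1-x_2)$ as an operator on $L^2(\Omega^2)$. Write $u_s\otimes u_s=1+D_s$. Then $\|D_s\|\le4|s|$, $\|D_s+D_{-s}\|\le16s^2$, and
\[
D_s=\Pi D_s,\qquad\text{where}\quad\Pi=P\otimes1+(1-P)\otimes P .
\]
Estimating the operator norm by the Hilbert--Schmidt norm for each fixed $x_2$, we find
\[
\|v^{1/2}(P\otimes1)\|^2\le\sup_y\int v(x-y)(\phi_1^2+\phi_2^2)(x)\,dx\le4\ell^{-d}\|v\|_1 .
\]
Hence $\|v^{1/2}\Pi\|^2\le16\ell^{-d}\|v\|_1$.

Let $\tilde A$ be the union of the cells within distance $R$ of $A$, and let $J$ be multiplication by $1_{\tilde A\times\tilde A}$. Functions in the range of $\Pi$ vanish unless $x_1\in A$ or $x_2\in A$. Moreover $J$ commutes with $D_s$. Therefore
\[
v^{1/2}D_s=Jv^{1/2}\Pi D_sJ .
\]
Put $X_A=\tr\gamma_2vJ$ and $Y_A=\ell^{-d}\|v\|_1\av{N_{\tilde A}^2}$. Since $\tr\gamma_2J\le\av{N_{\tilde A}^2}$, the Schwarz inequality for the trace gives
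\[
\tr\gamma_2D_s^*vD_s\le Cs^2Y_A,\qquad|\tr\gamma_2v(D_s+D_{-s})|\le Cs^2(X_AY_A)^{1/2}.
\]
So the interaction contributes at most $Cg(X_A+Y_A)s^2$, and we may take $K_A=C_\chi(I_A+gX_A+gY_A)$.

Each cell lies in at most $C(1+R/r)^d$ of the sets $\tilde A$, and each $\tilde A$ consists of at most $C(1+R/r)^d(\ell/r)^d$ cells. Thus
\[
\sum_AX_A\le C(1+R/r)^d\av V,\qquad\sum_AY_A\le C(1+R/r)^{2d}\|v\|_1M|\Lambda| .
\]
This proves the bound on $\sum_AK_A$.
\end{proof}

We now measure $O_\vartheta$ approximately and apply Lemma \ref{lm:dia} when the outcome is positive.

\begin{lemma}\label{lm:phase}
For every $\vartheta$ we have $\av{(O_\vartheta)_+}\le2(K_A/b)^{1/3}+T/b$.
\end{lemma}

\begin{proof}
Write $O=O_\vartheta$. This operator has finite spectrum. For $\tau>0$ and $t\in\R$ put
\begin{gather*}
\Theta_t=(2\pi\tau^2)^{-1/4}\exp\Big(-\frac{(O-t)^2}{4\tau^2}\Big),\\
p_+\Sigma_+=\int_0^\infty\Theta_t\Gamma\Theta_t\,dt,\qquad p_-\Sigma_-=\int_{-\infty}^0\Theta_t\Gamma\Theta_t\,dt,
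\end{gather*}
where $\Sigma_\pm$ have trace one. Since $\int\Theta_t^2dt=1$, we have $p_++p_-=1$. Let $\mu$ be the centred Gaussian law with variance $1/(4\tau^2)$. Then
\[
\Sigma:=p_+\Sigma_++p_-\Sigma_-=\int U_s\Gamma U_s^*\,\mu(ds).
\]
Indeed, both sides multiply the block of $\Gamma$ between the eigenvalues $y,y'$ of $O$ by $e^{-(y-y')^2/(8\tau^2)}$.

Lemma \ref{lm:cost} gives $\tr H\Sigma\le\av H+K_A/(4\tau^2)$. In particular $\Sigma_\pm$ have finite energy. By concavity $S(\Sigma)\ge S(\Gamma)$. Together with \eqref{eq:ent} this yields
\[
p_+\cF(\Sigma_+)+p_-\cF(\Sigma_-)\le\cF(\Gamma)+\frac{K_A}{4\tau^2}+T\log2 .
\]
On the other hand $\cF(\Sigma_-)\ge\cF(\Gamma)$, and $\cF(\Sigma_+)\ge\cF(\Gamma)+b\tr O\Sigma_+$ by Lemma \ref{lm:dia}. Hence
\[
b\,p_+\tr O\Sigma_+\le\frac{K_A}{4\tau^2}+T .
\]
If $\Phi$ is the standard normal distribution function, then $p_+\tr O\Sigma_+=\av{O\,\Phi(O/\tau)}$. For real $y$ we have $y_+-y\Phi(y/\tau)=|y|\Phi(-|y|/\tau)\le\tau$. So $\av{O_+}\le\tau+K_A/(4b\tau^2)+T/b$, and it remains to take $\tau=(K_A/b)^{1/3}$.
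\end{proof}

\begin{proof}[Proof of Theorem \ref{th:key}]
Let $A\in\cP_i$. We have $\chi_A=\|\chi_{A_1}\|_2(\phi_1+\phi_2)$, and $m(tf)=tm(f)$ for $t>0$. Also $\bar n\le\av{N_A}$. Lemmas \ref{lm:two} and \ref{lm:phase} give
\[
m(\chi_{A_1})+m(\chi_{A_2})-m(\chi_A)\le C\ell^{d/2}\Big((K_A\ell^\alpha)^{1/6}+(T\ell^\alpha)^{1/2}+\av{N_A}^{1/4}+1\Big).
\]
There are $|\Lambda|\ell^{-d}$ boxes in $\cP_i$. The mean of $K_A$ over them is at most $C_\chi\kappa\ell^d$, and the mean of $\av{N_A}$ is at most $\rho\ell^d$. By concavity,
\begin{multline*}
\sum_{A\in\cP_{i-1}}m(\chi_A)-\sum_{A\in\cP_i}m(\chi_A)\\
\le C_\chi|\Lambda|\Big((\kappa\ell^{\alpha-2d})^{1/6}+(T\ell^{\alpha-d})^{1/2}+(\rho\ell^{-d})^{1/4}+\ell^{-d/2}\Big).
\end{multline*}
Here $\ell=2^{i/d}r$, while $\kappa$ does not depend on $i$. We have $\alpha<2\le2d$, and $\alpha<d$ if $T>0$. So the sum of the right side over $i\ge1$ is at most $C_\chi|\Lambda|\cR(r)$. The left side telescopes to $\sum_{Q\subset\Lambda}m(\chi_Q)-m(\chi_\Lambda)$. Now \eqref{eq:key} follows from \eqref{eq:n0}.
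\end{proof}

\section{Condensation in the ground state}

From now on constants may also depend on $v$, $\chi$ and the parameters fixed in each statement, but never on $L$. Given $r_0$ not exceeding the side of $\Lambda$, we always choose $p$ so that $r_0\le r<2r_0$.

On the torus the constant trial function gives, for $T=0$ and $g>0$,
\begin{equation}\label{eq:trial}
\av{H_0}+g\av V\le\tfrac12g\|v\|_1\rho N .
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:rate}]
By \eqref{eq:trial} and \eqref{eq:M}, both $M$ and $\kappa$ are bounded uniformly in $r\ge1$ and $L$. Apply Theorem \ref{th:key} and translation invariance.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:weak}]
We must show that the local order parameter is close to $\sqrt\rho$. Fix $0<\epsilon<1/10$ and choose $\chi$ with $\eta\le\epsilon$. By \eqref{eq:trial} and \eqref{eq:M}, we have $M\le C$ and $\kappa\le C$ uniformly in $0<g\le1$ and $r\ge1$. Hence we can fix $r_0\ge1$, independent of $g$ and $L$, such that for $r\ge r_0$
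\[
C_\chi\cR(r)\le\epsilon\sqrt\rho,\qquad\rho r^d\ge1/\epsilon,\qquad\bar v:=r^{-2d}\iint_{Q\times Q}v(x-y)\,dx\,dy\ge(1-\epsilon)\|v\|_1r^{-d}.
\]
All cells have the same expectations, so we fix one cell $Q$. Let $I$ be the projection on $\{N_Q\le k\}$. Since $\av{N_Q^2}=Mr^{2d}$, we can fix $k$, independent of $g$ and $L$, so that
\[
\av{(1-I)N_Q}\le Mr^{2d}/k\le\epsilon\rho r^d .
\]
Below $o(1)$ denotes a quantity that tends to zero as $g\to0$, uniformly in $L$. By \eqref{eq:loc} and \eqref{eq:trial}, $\av{N_Q^+}=o(1)$.

Let $V_Q$ be the interaction between the particles in $Q$. By \eqref{eq:trial}, $\av{V_Q}\le\frac12\|v\|_1\rho^2r^d$. Let $P_Q$ be the projection on $\{N_Q^+=0\}$, and put
\[
X=I\big(V_Q-\tfrac12\bar vN_Q(N_Q-1)\big).
\]
Functions in the range of $P_Q$ are constant in every variable that lies in $Q$. Hence $P_QXP_Q=0$. Since $\|X\|\le k^2\|v\|_\infty$ and $1-P_Q\le N_Q^+$, we obtain
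\[
|\av X|\le2\|X\|\av{1-P_Q}^{1/2}=o(1).
\]
It follows that $\av{IN_Q(N_Q-1)}\le(1-\epsilon)^{-1}(\rho r^d)^2+o(1)$.

Let $Y=r^{-d}I\,\cN(\chi_Q)$. By the last estimate and \eqref{eq:loc}, for small $g$ we have
\begin{gather*}
\av{Y^2}\le\av{IN_Q^2}\le(1+4\epsilon)(\rho r^d)^2,\\
\av Y\ge(1-2\epsilon)\av{IN_Q}-\av{N_Q^+}\ge(1-4\epsilon)\rho r^d .
\end{gather*}
H\"older's inequality gives
\[
r^{-d}m(\chi_Q)\ge r^{-d/2}\av{Y^{1/2}}\ge r^{-d/2}\av Y^{3/2}\av{Y^2}^{-1/2}\ge(1-8\epsilon)\sqrt\rho .
\]
By Theorem \ref{th:key}, $n_0\ge(1-9\epsilon)^2N$. As $\epsilon$ is arbitrary, the theorem follows.
\end{proof}

At low density \eqref{eq:M} is too weak, and we replace it by a local exclusion estimate. For related bounds see \cite{LPS}.

\begin{lemma}\label{lm:dilute}
Let $\alpha<d$ and $T=0$. There is $C=C_v$ such that for $r\ge R_0$
\[
M\le\rho r^{-d}+C\av{H_0+V}/|\Lambda| .
\]
\end{lemma}

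\begin{proof}
Put $R_1=R_0/\sqrt d$. We first show that for every cube $B$ of side $s>R_1/2$ and every $y\in B$,
\begin{equation}\label{eq:cap}
s^{-d}\int_B|f|^2\le C\Big(\cE_B(f)+\int_Bv(x-y)|f(x)|^2dx\Big).
\end{equation}
Take dyadic cubes $B=B_0\supset\dots\supset B_n\ni y$ of sides $s_i=2^{-i}s$, with $R_1/2<s_n\le R_1$. By \eqref{eq:gap},
\[
|f_{B_i}-f_{B_{i+1}}|\le Cs_i^{(\alpha-d)/2}\cE_B(f)^{1/2}.
\]
Since $\alpha<d$, the sum of these differences is at most $C\cE_B(f)^{1/2}$. Also $v(\cdot-y)\ge v_0$ on $B_n$. So $|f_B|^2$ is bounded by the right side of \eqref{eq:cap}. One more use of \eqref{eq:gap} proves \eqref{eq:cap}.

For $n\ge2$ let $l(n)\ge0$ be the largest integer $l$ with $2^{ld}\le n/2$ and $2^{-l}r>R_1/2$. Put $s(n)=2^{-l(n)}r$. If a cell contains $n\ge2$ particles, divide it into cubes of side $s(n)$. At least $n-2^{l(n)d}\ge n/2$ of these particles share their small cube with another particle.

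Fix an index $i$ and the positions of all the other particles. In each cell that contains $n-1\ge1$ of them, apply \eqref{eq:cap}, in the variable $x_i$, to the ground state on every cube of side $s(n)$ that contains one of them. Integrating and summing over $i$, we obtain
\begin{equation}\label{eq:excl}
\sum_Q\av{1_{\{N_Q\ge2\}}\,N_Q\,s(N_Q)^{-d}}\le C\av{H_0+V}.
\end{equation}

Let $n\ge2$ and $l=l(n)$. If $2^{(l+1)d}>n/2$, then $n\,s(n)^{-d}\ge cn^2r^{-d}$. Otherwise $R_1/2<s(n)\le R_1$, and the interaction of $n$ particles in the cell is at least
\[
\tfrac12v_0(n^22^{-ld}-n)\ge\tfrac14v_0n^22^{-ld}\ge cn^2r^{-d}.
\]
With \eqref{eq:excl} this gives $r^{-d}\sum_Q\av{1_{\{N_Q\ge2\}}N_Q^2}\le C\av{H_0+V}$. The cells with one particle contribute at most $\rho r^{-d}$ to $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:dens}]
Here the constants depend on $g$ but not on $\rho$.

(i) Take $r_0=c_0\rho^{-1/\alpha}$. By \eqref{eq:sigma} and \eqref{eq:trial}, we can fix $c_0>0$ so that $\sigma\ge\rho/2$. Since $\alpha<d$, both $r$ and $\rho r^d$ tend to infinity as $\rho\to0$. For small $\rho$, Lemma \ref{lm:dilute} and \eqref{eq:trial} give $M\le C\rho^2$. Hence $\kappa\le C\rho r^{-\alpha}$ and
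\[
\cR(r)\le C\sqrt\rho\,\big((\rho r^d)^{-1/3}+(\rho r^d)^{-1/4}+(\rho r^d)^{-1/2}\big).
\]
By \eqref{eq:holder} the first term on the right of \eqref{eq:key} is at least $c\sqrt\rho$. It dominates when $\rho$ is small.

(ii) Expanding $v$ in a Fourier series and keeping only the constant term, we get $\sum_{i,j}v(x_i-x_j)\ge\|v\|_1\rho N$. Thus $V\ge\frac12\|v\|_1\rho N-\frac12v(0)N$, and \eqref{eq:trial} gives $\av{H_0}\le\frac12gv(0)N$. By \eqref{eq:sigma} we can fix $r_0$, independent of $\rho$, so that $\sigma\ge\rho/2$. For $\rho\ge1$, \eqref{eq:M} and \eqref{eq:trial} give $M\le C\rho^2$ and $\kappa\le C\rho^2$. Hence $\cR(r)\le C\rho^{1/3}$. The first term on the right of \eqref{eq:key} is again at least $c\sqrt\rho$, and it dominates when $\rho$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:trap}]
Let $g\le1$ and $L^{-\alpha}\le g$. Fix a normalized $u\in C_c^\infty(\Rd)$. The trial function $\prod_iL^{-d/2}u(x_i/L)$ gives $\av H\le C_1gN$, with $C_1$ independent of $g$, $L$ and $q$. Therefore
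\[
\av{H_0}\le C_1gN,\qquad\av V\le C_1N,\qquad\int q_1(x/L)\varrho(x)\,dx\le C_1N .
\]
Choose $a$ so that $q_1\ge2C_1$ outside $[-a,a)^d$, and let $\Lambda=[-aL,aL)^d$. Then $\av{N_\Lambda}\ge N/2$, $\rho=(2a)^{-d}$ and $\sup_\Lambda q\le C$. By \eqref{eq:M}, $M\le C_2$ and $\kappa\le C_2$ for all $r\ge1$.

Fix $r_0\ge1$ so large that $C_\chi\cR(r)\le\frac12(\rho/4)^{3/2}C_2^{-1/2}$ for $r\ge r_0$. By \eqref{eq:sigma}, $\sigma\ge\frac38\rho-Cr_0^\alpha g\ge\rho/4$ for small $g$. Theorem \ref{th:key} and \eqref{eq:holder} give $n_0\ge cN$ for large $L$. The largest eigenvalue of $\gamma$ is at least $n_0$.
\end{proof}

\section{Positive temperature}

\begin{proof}[Proof of Theorem \ref{th:temp}]
(i) Put $\delta=\rho-\rho_c(T)$. Let $\cF_0$, $\Gamma_0$ be the free energy functional and the Gibbs state of $H_0$, and let $F_0=\cF_0(\Gamma_0)$. The state $\Gamma_0$ is diagonal in the momentum occupation numbers. In any occupation number eigenstate, the direct and the exchange parts of the expectation of $V$ are each at most $\frac12\|v\|_1N^2/L^d$, because $|\widehat v|\le\|v\|_1$. Using $\Gamma_0$ as a trial state, we get
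\begin{equation}\label{eq:free}
\cF_0(\Gamma)+g\av V\le F_0+g\|v\|_1\rho N .
\end{equation}
Since $\cF_0(\Gamma)\ge F_0$, this implies $\av V\le\|v\|_1\rho N$. By \eqref{eq:M}, $M\le C_1$ and $\kappa\le C_1$ for all $r\ge1$ and $0<g\le1$. As $\alpha<d$, we can fix $r_0\ge1$ such that
\[
C_\chi\cR(r)\le\tfrac12(\delta/32)^{3/2}C_1^{-1/2},\qquad r\ge r_0 .
\]
By Theorem \ref{th:key} and \eqref{eq:holder}, it suffices to prove that $\sigma\ge\delta/32$ for small $g$ and large $L$.

Put $k_0=1/(2\sqrt d\,r_0)$, and let $N_>$ be the number of particles with momentum $|k|>k_0$. For $0\le\tau<k_0^\alpha$ define
\[
\Xi(\tau)=\prod_{k\ne0}\Big(1-e^{-(|k|^\alpha-\tau1_{\{|k|>k_0\}})/T}\Big)^{-1}.
\]
Dropping the constraint that the nonzero modes contain at most $N$ particles, we have $\tr e^{-(H_0-\tau N_>)/T}\le\Xi(\tau)$. The variational principle gives
\begin{equation}\label{eq:tilt}
\tau\av{N_>}\le\cF_0(\Gamma)+T\log\Xi(\tau).
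\end{equation}

On the other hand, $e^{-F_0/T}=\Xi(0)\,\mathbf P(\sum_{k\ne0}\xi_k\le N)$, where the $\xi_k$ are independent geometric variables with means $(e^{|k|^\alpha/T}-1)^{-1}$. The sum of these means, divided by $L^d$, tends to $\rho_c(T)$. By Markov's inequality the probability is at least $\delta/(2\rho)$ for large $L$. So $F_0\le-T\log\Xi(0)+C$. Combining this with \eqref{eq:free}, \eqref{eq:tilt} and the convexity of $\log\Xi$, we obtain for $\tau>0$
\[
\av{N_>}\le\sum_{|k|>k_0}\big(e^{(|k|^\alpha-\tau)/T}-1\big)^{-1}+\frac{g\|v\|_1\rho N+C}\tau .
\]
Fix $\tau$ so small that the limit of the sum divided by $L^d$ is at most $\rho_c(T)+\delta/4$. Then $\av{N_>}\le(\rho_c(T)+\delta/2)L^d$ for small $g$ and large $L$. Equivalently, $\sum_{|k|\le k_0}n_k\ge\delta L^d/2$.

For $|k|\le k_0$ the phase $k\cdot x$ varies by at most $1$ on a cell. Hence $|\int\chi_Q(x)e^{-ik\cdot x}dx|\ge r^d/4$, and
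\[
\sigma=r^{-2d}L^{-d}\sum_kn_k\Big|\int\chi_Q(x)e^{-ik\cdot x}dx\Big|^2\ge\delta/32 .
\]

(ii) We use Bogoliubov's inequality (see e.g.\ \cite{DLS}),
\[
|\av{[X,Y]}|^2\le\frac1{2T}\av{YY^*+Y^*Y}\,\av{[[X,H],X^*]}.
\]
Let $e_k$ be the normalized plane waves. For $k\ne0$ take $X=\sum_ie^{-ik\cdot x_i}$ and $Y=\sum_i(\kb{e_k}{e_0})_i$. Then $\av{[X,Y]}=n_0-n_k$, and
\[
\tfrac12\av{YY^*+Y^*Y}=\av{\cN(e_0)\cN(e_k)}+\tfrac12(n_0+n_k)\le N(n_k+1).
\]
The operator $X$ commutes with $V$, and
\[
|k'+k|^\alpha+|k'-k|^\alpha-2|k'|^\alpha=2\int\cos(k'\cdot z)(1-\cos(k\cdot z))\nu(z)\,dz\le2|k|^\alpha .
\]
So $\av{[[X,H],X^*]}\le2N|k|^\alpha$, and therefore
\[
n_k+1\ge\frac{T(n_0-n_k)^2}{2N^2|k|^\alpha}.
\]

Suppose that $n_0\ge cN$ along a sequence $N\to\infty$. All but at most $2/c$ modes satisfy $n_k\le cN/2$, and for these $n_k+1\ge Tc^2/(8|k|^\alpha)$. Sum over such modes with $0<|k|\le1$ and divide by $L^d$. The left side stays bounded. The right side tends to infinity, because $\int_{|k|\le1}|k|^{-\alpha}dk=\infty$ for $\alpha\ge d$. This contradiction completes the proof.
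\end{proof}

\end{document}
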